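# Filtering Minkowski Sums: Tight Lower Bounds for Covering, Depth and Fitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many geometric problems on $n$ objects in $\mathbb R^d$ are solved by inspecting an arrangement of hyperplanes in about $n^d$ time. In the plane, this running time was long explained by the 3SUM hypothesis, which has now been refuted. In higher dimensions, standard hypotheses only accounted for a fraction of the exponent. In this article, we determine the exponent under the Strong Exponential Time Hypothesis (SETH). For every fixed $d\ge2$ and $\varepsilon>0$, SETH excludes time $\mathcal O(n^{d-\varepsilon})$ for the volume of a union of simplices, optimal linear classification and least median of squares regression in $\mathbb R^d$, and for Tukey depth in $\mathbb R^{d+1}$. It also excludes truly subquadratic algorithms for the area of a union of triangles, planar motion planning for a rod, the largest collinear subset of a point set, and the longest arithmetic progression. All bounds match known algorithms up to a factor $n^{o(1)}$. They follow from one reduction, in which a small geometric instance filters the entries of several implicit Minkowski sums at once.

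## 1 Introduction

Do $n$ strips cover a given square? Which line misclassifies the fewest of $n$ labeled points? Both questions can be answered by constructing an arrangement of lines and visiting all of its faces. In $\mathbb R^d$, this approach takes $\mathcal O(n^d)$ time [7], and for these and many related problems the exponent has not been improved since the 1980s.

Gajentaan and Overmars [14] explained the planar case by reductions from 3SUM. Whether the problems in their class can be solved in subquadratic time became Problem 11 of The Open Problems Project [5], which names the area of a union of triangles as its example. Alman and Vassilevska Williams [1] recently gave a truly subquadratic algorithm for 3SUM itself. The reductions point in the wrong direction to transfer this algorithm, so the geometric problems lost their lower bounds without gaining faster algorithms. For $d\ge3$, the exponent $d$ was not known to follow even from the $k$-SUM hypothesis.

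A related construction is the lower bound of Funke, Hespe, Sanders, Storandt and Truschel [13] for Pareto sums. They view the Minkowski sum of two sets of size $n$ as an implicit $n\times n$ matrix. In their reduction, each of only $\mathcal O(n)$ output points accounts for a whole antidiagonal $i+j=x$ of this matrix. A steep linear function of the index is added to the values, so that different antidiagonals cannot interfere. The result is a geometric problem of linear size that speaks about all $n^2$ entries.

A single family of antidiagonals only yields convolution problems, and these are now solvable in subquadratic time. We inspect the Minkowski sums $(1-t)A\oplus tB$ for several values of $t$, always at the same pair $(a,b)$. A suitable $t$ lets one entry reveal chosen parts of both $a$ and $b$. For example, $t=10$ gives
$$-9a+10b\equiv a \pmod 5,\qquad -9a+10b\equiv b\pmod 3 .$$
Any condition on $a\bmod 5$ and $b\bmod 3$ can thus be enforced by forbidding certain lines $-9a+10b=s$. We store one half of a truth assignment in the residues of $a$ and the other half in those of $b$. The forbidden lines then remove exactly the assignments that violate a formula.

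## 2 Related Work

Besides strip covering and the area of a union of triangles, the 3SUM-hard problems of [14] include halfplane depth, motion planning for a rod, and detecting three collinear points. Chan [3] saved logarithmic factors for some geometric 3SUM-hard problems. Erickson [8] computed longest arithmetic progressions in quadratic time, and 3SUM-hardness holds already for progressions of length three [6]. The lower bound of [13] rests on (min,+)-convolution, which reduces to 3SUM. Accordingly, integer Pareto sums of linear size can now be computed in subquadratic time as well [16].

In higher dimensions, three kinds of bounds were known.

- The Exponential Time Hypothesis gives $n^{\Omega(d)}$, for instance for maximum feasible subsystems [15] and for the verification of ReLU networks [12].
- Reductions from $(d+1)$-SUM [9] cannot exceed $n^{\lceil (d+1)/2\rceil}$, because that problem can be solved in roughly this time.
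- The exponent $d$ follows from the conjecture that detecting $d+1$ points on a hyperplane needs about $n^d$ time. This was shown by Erickson, Har-Peled and Mount [10] for least median of squares, and by Munteanu, Omlor and Phillips [20] for linear classification. That conjecture is proven in restricted decision tree models [11], but is not known to follow from SETH or a comparable hypothesis.

Several of our tools are borrowed. Storing a truth assignment in the residues of an integer goes back to Stockmeyer and Meyer [23]. Williams [25] and Chen [4] used Chinese remaindering for geometric lower bounds in growing dimension. Closest in spirit is Künnemann's reduction [18] from hypercliques to covering with axis-parallel boxes, which is tight for Klee's measure problem in $\mathbb R^3$. The gadgets in Sections 6.1 to 6.3 adapt constructions from [10, 12, 14]. Section 6.4 uses Behrend's spheres [2], which Solymosi and Stojaković [22] applied to collinear points. The new step is the reduction of Section 5, which loses only an arbitrarily small part of the exponent $d$.

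## 3 Contribution

Our main result is the following theorem.

**Theorem 1.** *Fix $d\ge2$ and $\varepsilon>0$. Unless SETH fails, no problem in Table 1 can be solved in time $\mathcal O(n^{e-\varepsilon})$, where $e$ is its listed exponent.*

**Table 1.** Each problem has a known real RAM algorithm with running time $n^e\log^{\mathcal O(1)}n$.

| Problem | Space | $e$ | Algorithm | Lower bound |
|---|---|---|---|---|
| Point on most hyperplanes, or in most halfspaces | $\mathbb R^d$ | $d$ | via [7] | 6.1 |
| Maximum of a ReLU network with one hidden layer | $\mathbb R^d$ | $d$ | via [7] | 6.1 |
| Linear classification with fewest errors | $\mathbb R^d$ | $d$ | via [7] | 6.2 |
| Tukey depth of a point | $\mathbb R^{d+1}$ | $d$ | [21] | 6.2 |
| Least median of squares regression | $\mathbb R^d$ | $d$ | [10] | 6.2 |
| Slabs cover a box; volume of a union of simplices | $\mathbb R^d$ | $d$ | via [7] | 6.3 |
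| Motion planning for a rod among segments | $\mathbb R^2$ | $2$ | [24] | 6.3 |
| Largest collinear subset | $\mathbb R^2$ | $2$ | via [7] | 6.4 |
| Longest arithmetic progression | $\mathbb Z$ | $2$ | [8] | 6.4 |

- For $d=2$, the theorem answers the question of [5] negatively for the listed problems, assuming SETH.
- For $d\ge3$, these are to our knowledge the first tight bounds for these problems under a standard hypothesis of fine-grained complexity.
- SETH can be replaced by its weaker Max-SAT version or by the hyperclique hypothesis. The reductions themselves are unconditional and deterministic, and they produce numbers with logarithmically many bits.

Our bounds do not cover the detection of *three* collinear points, which remains open.

## 4 Formal Definitions

All our reductions start from the following problem.

**Definition 1 (Constraint satisfaction).** Let $k\ge h\ge2$ be constants. An instance of $(h,k)$-CSP has variables $u_1,\dots,u_k$ with values in $\{0,\dots,N-1\}$. For each set $C$ of $h$ variables, a table lists the allowed value tuples. The task is to decide whether some assignment is allowed by all tables.

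For geometric inputs, $n$ denotes the number of objects and $L$ the maximum bit length of a rational coordinate. Algorithms may be randomized with bounded error. Hardness hypotheses refer to the same machine model as the algorithms.

**Definition 2 ($d$-hardness).** A problem is *$d$-hard* if the following holds for every $\varepsilon>0$. If the problem can be solved in time $n^{d-\varepsilon}L^{\mathcal O(1)}$, then there is a $\delta>0$ such that, for every $h$ and all sufficiently large multiples $k$ of $d$, $(h,k)$-CSP can be solved in time $\mathcal O(N^{(1-\delta)k})$.

Note that $\delta$ does not depend on $h$. SETH [17] states that there is no $\delta>0$ such that, for every $h$, satisfiability of $h$-CNF formulas with $v$ variables can be decided in time $\mathcal O(2^{(1-\delta)v})$. Its Max-SAT version makes the same claim about maximizing the number of satisfied clauses. The hyperclique hypothesis [19] states that for all $k>h\ge3$, a $k$-clique in an $h$-uniform hypergraph with $N$ vertices cannot be found in time $\mathcal O(N^{k-\varepsilon})$ for any $\varepsilon>0$. The connection to Definition 2 is standard.

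**Lemma 1.** *If a $d$-hard problem can be solved in time $n^{d-\varepsilon}L^{\mathcal O(1)}$, then all three hypotheses fail.*

*Proof.* Given a hypergraph, let each variable range over its vertices, and allow a tuple if its $h$ entries form a hyperedge. The solutions are the ordered $k$-cliques.

Given an $h$-CNF formula, split its variables into $k$ blocks of size at most $\lceil v/k\rceil$. Treat each block as one CSP variable, so $N=2^{\lceil v/k\rceil}$. Assign each clause to a set $C$ of $h$ blocks that contains its variables. Now guess, for each $C$, how many of its clauses are satisfied, and allow the tuples that attain this number. As $k$ is constant, there are polynomially many guesses. Hence Max-$h$-SAT, and in particular $h$-SAT, is solved in time $2^{(1-\delta)v}v^{\mathcal O(1)}$. ∎

We next define our intermediate problem. Let $e_0$ be the origin of $\mathbb R^{d-1}$, and let $e_1,\dots,e_{d-1}$ be the unit vectors.

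**Definition 3 (Minkowski filtering).** An instance has positive integer parameters $Q,Z$, and we put $W:=dQZ$. It consists of a set $T\subseteq\{0,\dots,Q\}^{d-1}$ of *posts* and a set $S_t\subseteq\{-W,\dots,W\}$ for each $t\in T$. We require $e_r\in T$ and $S_{e_r}\subseteq\{0,\dots,Z-1\}$ for $r=0,\dots,d-1$. A *solution* is an affine function $f:\mathbb R^{d-1}\to\mathbb R$ with $f(t)\in S_t$ for all $t\in T$.

We write $m:=|T|$ and $M:=\sum_t|S_t|$, and we assume that no $S_t$ is empty. An affine function is determined by the values $z_r=f(e_r)$ through
$$f(t)=z_0+\sum_{r=1}^{d-1}t_r(z_r-z_0). \tag{1}$$
Thus $f(t)$ is an entry of a Minkowski sum of scaled copies of $S_{e_0},\dots,S_{e_{d-1}}$, and $S_t$ acts as a filter on this sum. Equation (1) also gives the following bound.

**Observation 1.** *If $z_0,\dots,z_{d-1}\in[0,Z]$, then $|f(t)|\le W$ for all $t\in[0,Q]^{d-1}$. In particular, adding a new post $t$ with $S_t=\{-W,\dots,W\}$ does not change the solutions.*

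## 5 Conditional Lower Bound

In this section, we reduce constraint satisfaction to Minkowski filtering. Each of the $d$ values $z_r$ stores $k/d$ variables, and each table is checked at one post.

**Theorem 2.** *Let $k$ be a multiple of $d$. An instance of $(h,k)$-CSP can be transformed into an equivalent instance of Minkowski filtering with*
$$m\le d+\tbinom kh,\qquad Q=\mathcal O(N^h),\qquad Z=\mathcal O(N^{k/d}).$$
*The transformation takes time $W\log^{\mathcal O(1)}W$.*

*Proof.* Let $p_1,\dots,p_k$ be the first $k$ primes that are at least $N$. By Bertrand's postulate, they are at most $2^kN$. Split the variables into $d$ groups of size $k/d$, and let $r(i)\in\{0,\dots,d-1\}$ be the group of $u_i$. Set
$$Z:=\max_r\prod_{i:\,r(i)=r}p_i,\qquad Q:=\max_{|C|=h}\ \prod_{i\in C}p_i .$$
For each set $C$ of $h$ variables, apply the Chinese remainder theorem to each coordinate. This gives a point $t^C\in\{0,\dots,Q\}^{d-1}$ with
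$$t^C\equiv e_{r(i)}\pmod{p_i}\qquad\text{for all } i\in C .$$

The posts are the points $e_r$ and $t^C$. At $e_r$, we allow the values $0,\dots,Z-1$. At $t^C$, we allow an integer $s\in[-W,W]$ if the tuple $(s\bmod p_i)_{i\in C}$ is listed in the table of $C$. If several posts coincide, we intersect their sets. The bounds on size and time are immediate.

Consider any affine $f$ whose values $z_r=f(e_r)$ are integers. By (1), $f$ has integer coefficients, so it maps congruent points to congruent values. Therefore
$$f(t^C)\equiv z_{r(i)}\pmod{p_i}\qquad\text{for all } i\in C. \tag{2}$$

Suppose that $u$ satisfies the CSP. Choose $z_r\in\{0,\dots,Z-1\}$ with $z_r\equiv u_i\pmod{p_i}$ for all $i$ in group $r$, and define $f$ by (1). We have $|f(t^C)|\le W$ by Observation 1. By (2), the residues of $f(t^C)$ form the allowed tuple $(u_i)_{i\in C}$. Hence $f$ is a solution.

Conversely, let $f$ be a solution. Then all $z_r$ are integers. Put $u_i:=z_{r(i)}\bmod p_i$. By (2), the tuple $(u_i)_{i\in C}$ equals $(f(t^C)\bmod p_i)_{i\in C}$, which is listed in the table of $C$. Every variable occurs in some table, so in particular $u_i<N$. Hence $u$ satisfies the CSP. ∎

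The instance has size about $N^{k/d+h}$. The additive term $h$ becomes negligible for large $k$, which gives a convenient criterion.

**Corollary 1.** *Suppose that Minkowski filtering with constant $m$ reduces, in time $W\log^{\mathcal O(1)}W$, to one instance of a problem with $n=\mathcal O(W)$ and $L=\mathcal O(\log W)$. Then this problem is $d$-hard.*

*Proof.* We may assume $\varepsilon\le1/2$. An algorithm with running time $n^{d-\varepsilon}L^{\mathcal O(1)}$ solves $(h,k)$-CSP in time $N^{(k/d+h)(d-\varepsilon)}\log^{\mathcal O(1)}N$. The exponent is less than $k-\varepsilon k/d+hd$, which is at most $(1-\varepsilon/(2d))k$ once $k\ge2hd^2/\varepsilon$. So $\delta=\varepsilon/(2d)$ works for every $h$. ∎

Some geometric problems can only enforce $f(t)\in S_t$ approximately. The next lemma shows that this suffices. Throughout, let $\eta:=1/(4dQ)$.

**Lemma 2.** *If an affine function $f$ satisfies $\operatorname{dist}(f(t),S_t)<\eta$ for all $t\in T$, then the instance has a solution.*

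*Proof.* Let $f^*$ be the affine function for which $f^*(e_r)$ is the element of $S_{e_r}$ nearest to $f(e_r)$. Applying (1) to $f-f^*$ gives $|f(t)-f^*(t)|\le\eta+2\eta(d-1)Q$ at every post. Hence
$$\operatorname{dist}(f^*(t),S_t)\le2\eta+2\eta(d-1)Q\le 2dQ\eta=\tfrac12 .$$
Since $f^*(t)$ is an integer, it lies in $S_t$. ∎

## 6 Lower Bounds for Geometric Problems

We now translate Minkowski filtering into the problems of Table 1. The constructions in Sections 6.1 to 6.3 use $\mathcal O(M+m)$ objects, each computed with a constant number of arithmetic operations. For them, Corollary 1 applies as soon as equivalence is shown. Section 6.4 needs an additional step.

### 6.1 Depth in Arrangements

We begin with the most direct translations. Identify $f$ with the point $z=(z_0,\dots,z_{d-1})\in\mathbb R^d$, and write $\ell_t(z):=f(t)$. By (1), $\ell_t$ is a linear function whose coefficients sum to one. Let $\operatorname{hits}(z)$ be the number of posts with $\ell_t(z)\in S_t$. The solutions are exactly the points with $\operatorname{hits}(z)=m$.

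Consider the $M$ hyperplanes $\ell_t=s$ with $s\in S_t$. A point $z$ lies on exactly $\operatorname{hits}(z)$ of them. If we replace each hyperplane by the two closed halfspaces it bounds, then $z$ lies in exactly $M+\operatorname{hits}(z)$ halfspaces.

A ReLU network with one hidden layer of $n$ neurons computes a function $\sum_{i=1}^n c_i[\langle a_i,z\rangle+b_i]_+$, where $[y]_+=\max(y,0)$. The function
$$\Lambda(y):=[1-2|y|]_+=2[y+\tfrac12]_+-4[y]_++2[y-\tfrac12]_+$$
needs three neurons. In the sum $\sum_{t\in T}\sum_{s\in S_t}\Lambda(\ell_t(z)-s)$, each post contributes at most one, with equality exactly if $\ell_t(z)\in S_t$. So the network attains the value $m$ if and only if there is a solution.

**Corollary 2.** *In $\mathbb R^d$, finding a point on the most hyperplanes, finding a point in the most halfspaces, and maximizing a ReLU network with one hidden layer are $d$-hard.*

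### 6.2 Classification and Robust Statistics

In *linear classification*, we are given points $x_i\in\mathbb R^d$ with labels $\chi_i=\pm1$. We seek an affine function $g$ that maximizes the number of *correct* points, which are those with $\chi_ig(x_i)>0$.

For every $t\in T$ and $s\in S_t$, we create a pair of points: $(t,s+\eta)$ with label $+1$, and $(t,s-\eta)$ with label $-1$.

**Lemma 3.** *Some $g$ has at least $M+m$ correct points if and only if the filtering instance has a solution.*

*Proof.* Given a solution $f$, take $g(t,y)=y-f(t)$. At each post, both points of the pair with $s=f(t)$ are correct. Every other pair has exactly one correct point. The total is $M+m$.

Conversely, suppose that $g$ has at least $M+m$ correct points. Then at least $m$ pairs are entirely correct. Such a pair satisfies $g(t,s-\eta)<0<g(t,s+\eta)$. Hence $g$ is strictly increasing in its last coordinate, and its zero set is the graph of an affine function $f$. A pair is entirely correct exactly if $|f(t)-s|<\eta$, and this holds for at most one $s$ per post. So it holds at every post, and Lemma 2 gives a solution. ∎

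The *Tukey depth* of the origin among points $q_i\in\mathbb R^{d+1}$ is the minimum, over $w\ne0$, of the number of indices with $\langle w,q_i\rangle\ge0$. Put $q_i:=-\chi_i(x_i,1)$ and $g_w(x):=\langle w,(x,1)\rangle$. Then $\langle w,q_i\rangle\ge0$ holds exactly if $x_i$ is not correct for $g_w$. So the depth equals the minimum number of classification errors.

In *least median of squares regression*, we are given points $(t_i,y_i)\in\mathbb R^{d-1}\times\mathbb R$. We seek an affine $f$ that minimizes the median of the residuals $|y_i-f(t_i)|$.

Let $\Delta:=W+1$. For every $t\in T$ and $s\in S_t$, we create the pair $(t,s-\Delta)$, $(t,s+\Delta)$. We add the outliers $(e_0,5\Delta j)$ for $j=1,\dots,2m-1$. There are $2M+2m-1$ points in total, so the median residual is the $(M+m)$-th smallest.

**Lemma 4.** *Some $f$ has median residual at most $\Delta$ if and only if the filtering instance has a solution.*

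*Proof.* Say that $f$ *fits* a point if its residual is at most $\Delta$. Of the pair for $(t,s)$, it fits both points if $f(t)=s$, one point if $0<|f(t)-s|\le2\Delta$, and no point otherwise. A solution satisfies $|f(t)-s|\le2W$ for all pairs, so it fits $M+m$ points.

Conversely, suppose that $f$ fits at least $M+m$ points. It fits at most one outlier. If it fits one, then $f(e_0)\ge4\Delta$, so it fits no point of a pair at $e_0$. The total would then be at most $(M-|S_{e_0}|)+(m-1)+1<M+m$. Hence $f$ fits no outlier. It must therefore fit both points of $m$ pairs, which means $f(t)\in S_t$ at every post. ∎

**Corollary 3.** *Linear classification in $\mathbb R^d$, least median of squares regression in $\mathbb R^d$, and Tukey depth in $\mathbb R^{d+1}$ are $d$-hard.*

### 6.3 Covering and Motion Planning

For each post, consider the set of forbidden values
$$G_t:=\{y\in[-W-1,W+1]:\operatorname{dist}(y,S_t)\ge\eta\}.$$
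It consists of $|S_t|+1$ closed intervals. For each such interval $I$, we create the slab $\ell_t^{-1}(I)\subseteq\mathbb R^d$.

**Lemma 5.** *The slabs cover the box $[0,Z]^d$ if and only if the filtering instance has no solution.*

*Proof.* By Observation 1, every point $z$ of the box satisfies $|\ell_t(z)|\le W$. So $z$ is uncovered exactly if $\operatorname{dist}(\ell_t(z),S_t)<\eta$ for all $t$. Every solution is such a point. Conversely, such a point yields a solution by Lemma 2. ∎

The intersection of a slab with the box is a polytope of constant complexity, and we split it into $\mathcal O(1)$ simplices. The uncovered part of the box is relatively open, so it is either empty or has positive volume. Hence the union of the simplices has volume $Z^d$ exactly if there is no solution.

For *motion planning*, let $d=2$. The task is to decide whether a segment, the rod, can be moved continuously between two given positions without touching any of $n$ obstacle segments. Let $\tau:=\max T$ and $\Omega:=[0,\tau]\times[-W-1,W+1]$. The rod has length $\lambda:=2(\tau+2W+3)$, which is more than twice the diameter of $\Omega$. The obstacles are:

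- the walls $\{t\}\times G_t$ for $t\in T$;
- the top and bottom sides of $\Omega$;
- the boundary of the chamber $[-6\lambda,0]\times[-3\lambda,3\lambda]$, except for the gaps of the wall at $t=0$.

The rod starts with its midpoint at the center of the chamber. Its target position lies more than $2\lambda$ to the right of all obstacles.

**Lemma 6.** *The rod can reach its target if and only if the filtering instance has a solution.*

*Proof.* In any feasible motion, the midpoint leaves the chamber, so at some moment it lies in a gap of the wall at $t=0$. The rod is then not vertical, because the gap has length $2\eta<\lambda$. Its right half starts in $\Omega$ and is longer than the diameter of $\Omega$. It avoids the top and bottom sides, so it leaves $\Omega$ through the right side and passes every wall in a gap. The line through the rod is thus the graph of a function to which Lemma 2 applies.

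Conversely, let $f$ be a solution. Its graph passes every wall in a gap, and by Observation 1 it avoids the top and bottom of $\Omega$. Consider the part of the graph to the left of $(0,f(0))$, at distance between $\lambda/2$ and $3\lambda/2$ from that point. It lies in the interior of the chamber. We rotate the rod at the center until it is parallel to the graph, and then translate it onto this part. The translation is free because the chamber is convex. Finally, we slide the rod along the graph until it is far to the right of all obstacles, and move it to the target. ∎

**Corollary 4.** *Deciding whether slabs cover a box and computing the volume of a union of simplices in $\mathbb R^d$ are $d$-hard. Planar motion planning for a rod is $2$-hard.*

### 6.4 Collinear Points and Arithmetic Progressions

Let again $d=2$. A solution corresponds to $m$ collinear points among the points $(t,s)$ with $s\in S_t$. However, each post already carries many points on a vertical line. We remove these lines by replacing numbers with vectors on a sphere.

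By Observation 1, we may assume $m\ge3$. Fix a constant $D$, and let
$$B:=\lceil Z^{1/D}\rceil,\qquad \varphi(v):=\sum_{i=0}^{D-1}v_iB^i\quad\text{for }v\in\mathbb R^D .$$
For $\gamma\in\{0,\dots,DB^2\}^3$, let $V_\gamma$ be the set of all points $(v,t)$ with $t\in T$ and $v\in\{-QB,\dots,QB\}^D$ such that
$$\varphi(v)\in S_t\qquad\text{and}\qquad\|v\|^2=(1-t)^2\gamma_1+2t(1-t)\gamma_2+t^2\gamma_3 .$$
There are $\mathcal O(Z^{6/D})$ choices of $\gamma$. Each $V_\gamma$ is found by testing $\mathcal O(Q^{D+1}Z)$ candidates.

**Lemma 7.** *If some $V_\gamma$ contains $m$ collinear points, then the filtering instance has a solution. Conversely, if it has a solution, then some $V_\gamma$ contains the $m$ points $((1-t)x+tx',\,t)$, $t\in T$, for two fixed vectors $x,x'$.*

*Proof.* The points of $V_\gamma$ with the same $t$ lie on a sphere, so no three of them are collinear. A line with $m\ge3$ points of $V_\gamma$ is therefore the graph of an affine map $t\mapsto v(t)$, and it contains one point for each post. Then $f(t):=\varphi(v(t))$ is a solution.

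Conversely, let $f$ be a solution, and let $x,x'\in\{0,\dots,B-1\}^D$ be the base-$B$ digit vectors of $f(0)$ and $f(1)$. The entries of $v(t):=(1-t)x+tx'$ are at most $QB$ in absolute value. By linearity, $\varphi(v(t))=f(t)\in S_t$. The norm condition holds for $\gamma=(\|x\|^2,\langle x,x'\rangle,\|x'\|^2)$. ∎

It remains to return to dimensions one and two. As in [13], we add a steep multiple of the index $t$ to keep different posts apart. Let $R:=9(QB)^2$. For $u=(u_0,\dots,u_D)=(v,t)$, define
$$\pi_1(u):=tR^D+\sum_{i=0}^{D-1}v_iR^i,\qquad \pi_2(u):=\sum_{i=0}^{D}u_iR^{i(D+1)},\qquad \pi:=(\pi_1,\pi_2).$$

**Lemma 8.** *The map $\pi_1$ is injective on $V_\gamma$. Three points of $V_\gamma$ are in arithmetic progression exactly if their images under $\pi_1$ are. They are collinear exactly if their images under $\pi$ are.*

*Proof.* A sum $\sum_jc_jR^j$ with integers $|c_j|<R$ vanishes only if all $c_j$ vanish, since its lowest nonzero coefficient would be divisible by $R$. The entries of $u-u'$ and of $u-2u'+u''$ are at most $4QB<R$ in absolute value. This proves the first two claims.

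For the third claim, let $a=u'-u$ and $b=u''-u$. Then
$$\det(\pi(a),\pi(b))=\sum_{i,j=0}^{D}(a_ib_j-a_jb_i)\,R^{\,i+j(D+1)} .$$
The exponents are distinct, and the coefficients are at most $8(QB)^2<R$ in absolute value. So the determinant vanishes exactly if all $2\times2$ minors of $(a,b)$ vanish, that is, if $a$ and $b$ are linearly dependent. ∎

**Theorem 3.** *Finding a largest collinear subset of a planar point set and finding a longest arithmetic progression in a set of integers are $2$-hard.*

*Proof.* Apply Theorem 2. By Lemmas 7 and 8, there is a solution exactly if some set $\pi(V_\gamma)$ contains $m$ collinear points.

For progressions, we first use Observation 1 to extend $T$ to all of $\{0,\dots,Q\}$. If there is a solution, the points given by Lemma 7 form a progression of length $Q+1$, and so do their images under $\pi_1$. Conversely, apply Lemma 8 to the consecutive triples of a progression of length $Q+1$ in $\pi_1(V_\gamma)$. Its preimage is then a progression in $V_\gamma$. This preimage consists of $Q+1=|T|$ collinear points and yields a solution by Lemma 7.

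Now suppose that one of the two problems can be solved in time $n^{2-\varepsilon}L^{\mathcal O(1)}$ with $\varepsilon\le1/2$. Choose $D:=\lceil12/\varepsilon\rceil$. All numbers have $\mathcal O(\log N)$ bits. We try every $\gamma$, and we amplify the success probability if the algorithm is randomized. Up to polylogarithmic factors, the total time is
$$Z^{6/D}\,(Q^{D+1}Z)^{2-\varepsilon}\le Z^{2-\varepsilon/2}\,Q^{2D+2}=\mathcal O\big(N^{\,k-\varepsilon k/4+h(2D+2)}\big).$$
For every $h$ and all sufficiently large even $k$, the time is in $\mathcal O(N^{(1-\varepsilon/8)k})$. ∎

Theorem 1 now follows from Lemma 1, Corollaries 2 to 4, and Theorem 3.

### 6.5 Remarks

The hard instances are very restricted. Under SETH, each $\varepsilon>0$ determines constants $h$ and $k$ for which the reductions already give a contradiction. We may pad $T$ to exactly $m=d+\binom kh$ posts. Hence, for every $\varepsilon>0$, there is a constant $m$ such that neither of the following can be decided in time $\mathcal O(n^{2-\varepsilon})$:

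- whether $n$ strips with only $m$ different directions cover a square;
- whether $m$ of $n$ given points are collinear.

The bound for classification extends to approximation. An additive error of $\alpha=1/(3n)$ in the fraction of misclassified points determines the optimum exactly. So SETH excludes time $\mathcal O((n+1/\alpha)^{d-\varepsilon})$ for additive error $\alpha$.

## 7 Conclusions and Future Work

We showed that, under SETH, inspecting the whole arrangement is essentially optimal for a range of covering, depth and fitting problems in every fixed dimension. In the plane, their quadratic complexity therefore survives the refutation of the 3SUM hypothesis. One Minkowski sum, as in 3SUM and Pareto sum computation, admits subquadratic filtering. Constantly many differently weighted sums are enough to encode satisfiability.

Our constant $m$ grows as $\varepsilon$ tends to zero. It remains open whether a fixed number of collinear points, and three in particular, requires quadratic time. The same question arises for arithmetic progressions of fixed length at least four, since ours have length $Q+1$. Section 6.4 also does not extend directly to finding the hyperplane through the most points for $d\ge3$, because a flat can meet a sphere in many lattice points. Finally, it would be interesting to derive the planar bounds from the Orthogonal Vectors conjecture.

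## References

1. J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
2. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32, 1946.
3. T. M. Chan. More logarithmic-factor speedups for 3SUM, (median,+)-convolution, and some geometric 3SUM-hard problems. *ACM Trans. Algorithms* 16, 2019.
4. L. Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. *Theory of Computing* 16, 2020.
5. E. D. Demaine, J. S. B. Mitchell, J. O'Rourke (eds.). The Open Problems Project, Problem 11.
6. B. Dudek, P. Gawrychowski, T. Starikovskaya. All non-trivial variants of 3-LDT are equivalent. *STOC*, 2020.
7. H. Edelsbrunner, J. O'Rourke, R. Seidel. Constructing arrangements of lines and hyperplanes with applications. *SIAM J. Comput.* 15, 1986.
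8. J. Erickson. Finding longest arithmetic progressions. Manuscript, 1999.
9. J. Erickson. New lower bounds for convex hull problems in odd dimensions. *SIAM J. Comput.* 28, 1999.
10. J. Erickson, S. Har-Peled, D. M. Mount. On the least median square problem. *Discrete Comput. Geom.* 36, 2006.
11. J. Erickson, R. Seidel. Better lower bounds on detecting affine and spherical degeneracies. *Discrete Comput. Geom.* 13, 1995.
12. V. Froese, M. Grillo, C. Hertrich, M. Stargalla. Parameterized hardness of zonotope containment and neural network verification. Preprint, 2025.
13. D. Funke, D. Hespe, P. Sanders, S. Storandt, C. Truschel. Pareto sums of Pareto sets: Lower bounds and algorithms. arXiv:2409.10232, 2024.
14. A. Gajentaan, M. H. Overmars. On a class of $O(n^2)$ problems in computational geometry. *Comput. Geom.* 5, 1995.
15. P. Giannopoulos, C. Knauer, G. Rote. The parameterized complexity of some geometric problems in unbounded dimension. *IWPEC*, 2009.
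16. G. Gokaj, L. Marianczuk, C. Truschel. Output-sensitive algorithms for Pareto sum. arXiv:2612.04317, 2026.
17. R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. *J. Comput. Syst. Sci.* 62, 2001.
18. M. Künnemann. A tight (non-combinatorial) conditional lower bound for Klee's measure problem in 3D. *FOCS*, 2022.
19. A. Lincoln, V. Vassilevska Williams, R. Williams. Tight hardness for shortest cycles and paths in sparse graphs. *SODA*, 2018.
20. A. Munteanu, S. Omlor, J. M. Phillips. Hardness of high-dimensional linear classification. Preprint, 2026.
21. P. J. Rousseeuw, A. Struyf. Computing location depth and regression depth in higher dimensions. *Statistics and Computing* 8, 1998.
22. J. Solymosi, M. Stojaković. Many collinear $k$-tuples with no $k+1$ collinear points. *Discrete Comput. Geom.* 50, 2013.
23. L. J. Stockmeyer, A. R. Meyer. Word problems requiring exponential time. *STOC*, 1973.
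24. G. Vegter. The visibility diagram: A data structure for visibility problems and motion planning. *SWAT*, 1990.
25. R. Williams. On the difference between closest, furthest, and orthogonal pairs: Nearly-linear vs barely-subquadratic complexity. *SODA*, 2018.
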